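\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BN}{\mathbb{N}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\uk}{\underline{k}}
\newcommand{\hor}{\mathbf{h}}
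\newcommand{\ver}{\mathbf{v}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Quotients of finite growth and $S$-duality]
{Quantum loop algebras and their quotients of finite growth:\\
$S$-duality for Coulomb branches in affine types $D$ and $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the quotients of shifted quantum loop algebras that are domains of finite Gelfand--Kirillov
dimension, for every indecomposable symmetrizable Cartan matrix of rank at least two with no subdiagram
$A_1^{(1)}$. They are exactly the algebras of difference operators of Gerasimov--Kharchev--Lebedev--Oblezin.
We deduce $S$-duality for the affine quivers of types $D$ and $E$: the quantized $K$-theoretic Coulomb branch
with dimension vector $N\delta$ has automorphisms that induce $SL_2(\BZ)$ on charges, one of which exchanges
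Wilson and 't~Hooft operators. This is an analogue of Cherednik's Fourier transform, and it yields commuting
operators of Macdonald type. The automorphisms preserve the integral form away from the roots of unity other
than $1$. In particular, they act on the classical Coulomb branch.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary.}

The positive half of a quantum loop algebra can be realized as a Feigin--Odesskii shuffle algebra. Hu and
Tsymbaliuk~\cite{HT24} refined this realization to integral forms in types $B_n$ and $G_2$, as part of a program
to develop the loop presentation on its own terms and to carry it over to Kac--Moody algebras. A major use of such
integral forms is geometric. The quantum loop algebra maps to difference operators by the \emph{GKLO homomorphisms}
of~\cite{GKLO05,FT19a}. Shuffle elements go to monopole operators, and the images are the quantized $K$-theoretic
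Coulomb branches of~\cite{BFN18}, see~\cite{FT19b,Tsy23}. Both the shuffle realization and its link to Coulomb
branches are now available for quivers beyond finite type~\cite{Neg22,JN26,MW26}.

These quotients are defined through the loop presentation. It is therefore unclear how they behave under
symmetries that do not respect this presentation. The main instance is that of an affine Cartan matrix. The
quantum loop algebra is then the quantum toroidal algebra, and it has an automorphism that exchanges its two loop
directions, due to Miki~\cite{Mik99} in type $A$ and to Laurie~\cite{Lau24,Lau25} in other types. On the side of
gauge theory, Katz, Mayr and Vafa~\cite{KMV97} predicted that the four-dimensional theory of an affine $ADE$ quiver
with dimension vector $N\delta$ has a duality group which maps onto $SL_2(\BZ)$. The $K$-theoretic Coulomb branch
is the algebra of line operators of this theory, cf.~\cite{Kap06,CW23}. It should thus carry automorphisms that
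exchange Wilson lines (multiplication operators) and 't~Hooft lines (difference operators).

For the Jordan quiver, the algebra in question is the spherical double affine Hecke algebra of $GL_N$, and the
prediction is Cherednik's theorem~\cite{Che05}, see also~\cite{SV11}. Affine type $A$ is tied to the same Hecke
algebra by Schur--Weyl duality~\cite{VV96}, and some theories with gauge groups of rank one are tied to skein
algebras~\cite{AS24}. No such model is known in types $D$ and $E$, where to our knowledge the prediction has
remained open. We prove it here.

\medskip

Fix an affine Dynkin diagram of type $D$ or $E$, with vertex set $I$, extending vertex $0$ and minimal imaginary
root $\delta=\sum\delta_i\alpha_i$. Orient it so that every vertex is a source or a sink. Let $R\subset\BC(v)$ be
the ring of functions that are regular at $1$ and at all points of $\BC^\times$ which are not roots of unity.
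For $N\geq1$, let $\CA_N$ be the quantized $K$-theoretic Coulomb branch over $R$, with dimension vector $N\delta$
and no framing. It consists of difference operators in variables $w_a$, of which $N\delta_i$ have color $i(a)=i$.
It is graded by $\bigoplus_i\BZ\alpha_i\oplus\BZ\delta'$, where $\delta'$ is the degree of $w_a$.

Write $a\sim b$ if the colors agree, and $b\to a$ if there is an arrow from $i(b)$ to $i(a)$. For a set $J$ of
indices, let $D_J$ be the operator that multiplies all $w_a$ with $a\in J$ by $v^2$, and put
\begin{equation}\label{eq:cJ}
  c_J=\frac{\prod_{a\in J,\,b\notin J}^{b\to a}(1-v^{-1}w_b/w_a)}{\prod_{a\in J,\,b\notin J}^{b\sim a}(1-w_b/w_a)},
  \qquad
  m_J=\prod_{a\in J}^{i(a)\text{ sink}}w_a^{\delta_{i(a)}}\prod_{b\notin J}^{i(b)\text{ source}}w_b^{\delta_{i(b)}}.
\end{equation}
The \emph{Wilson operator} $\sW_{i,\pm r}$ is the $r$-th elementary symmetric function of the $w_a^{\pm1}$ of color
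$i$. With $|J|=\sum_{a\in J}\alpha_{i(a)}$, the \emph{'t~Hooft operators} are
\begin{equation}\label{eq:H}
  \sH_r=\sum_{|J|=r\delta}m_J^{-r}\,c_J\,D_J\qquad(1\leq r\leq N).
\end{equation}
The symbol $\doteq$ will mean equality up to a nonzero scalar.

\begin{Thm}\label{thm:duality}
The $R$-algebra $\CA_N$ has automorphisms $\sS$ and $\sT$ with the following properties.

\smallskip\noindent
(a) They are compatible with the grading, fix $\alpha_i$ for $i\neq0$, and act on $\delta,\delta'$ by the standard
generators of $SL_2(\BZ)$:
\[
  \sS\colon(\delta,\delta')\mapsto(\delta',-\delta),\qquad \sT\colon(\delta,\delta')\mapsto(\delta+\delta',\delta').
\]
(b) We have $\sS(\sW_{0,r})\doteq\sH_r$ and $\sS(\sH_r)\doteq\sW_{0,-r}$ for $1\leq r\leq N$.
\end{Thm}

Setting $v=1$, one gets Poisson automorphisms of the classical Coulomb branch. Moreover, the operators
\eqref{eq:H} commute and belong to a completely integrable system, see Corollary~\ref{cor:integrable}. We do not
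treat the roots of unity other than $1$.

\medskip

The automorphism $\sS$ comes from Laurie's automorphism of the toroidal algebra, whose existence we take as an
input. The difficulty is to show that it descends, since nothing in the definition of the GKLO homomorphism is
symmetric in the two loop directions. We overcome this by characterizing the GKLO quotients without reference to
any presentation. The characterization holds far beyond affine type. Let $U_\mu$ be the shifted quantum loop
algebra of a symmetrizable Cartan matrix $(a_{ij})_{i,j\in I}$, with commutative Cartan subalgebra $U^0$.

\beg{Thm}\label{thm:growth}
Assume that $(a_{ij})$ is indecomposable, that $|I|\geq2$, and that $a_{ij}=a_{ji}=-2$ never occurs.
The following conditions on a two-sided ideal $\fp\subset U_\mu$ are equivalent:

\smallskip\noindent
(a) $U_\mu/\fp$ is a domain of finite Gelfand--Kirillov dimension;

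\noindent
(b) $U_\mu/\fp$ is a domain in which the image of $U^0$ has finite transcendence degree;

\noindent
(c) $\fp$ is the kernel of one of the GKLO homomorphisms $\pi_{\uk,P}$ of Proposition~\ref{prop:gklo}.
\end{Thm}

For the toroidal algebra with trivial central charges, this leaves one quotient for each $N$ up to signs, and $N$
is determined by the growth. Thus every automorphism descends up to signs. This step applies in non-simply-laced
types as well, see Corollary~\ref{cor:descent}.

The closest earlier result known to us is that of Hernandez and Zhang~\cite{HZ24}: in finite type, simple modules
in category $\CO$ of a shifted Yangian factor through truncations. Our proof uses generic weight modules, as in the
theory of Galois orders of Futorny and Ovsienko~\cite{FO10}, and the fact that Drinfeld currents shift loop weights
by simple $\ell$-roots, cf.~\cite{MY14}. The new point is that over a domain all weights of the generic module are
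Galois conjugate. This alone determines their zeros and poles.

\subsection{Outline of the paper.}

\begin{itemize}
\item
Section~\ref{sec:pre} sets up the algebras and the GKLO homomorphisms, and states the results that we import
(Theorems~\ref{thm:shuffle},~\ref{thm:laurie},~\ref{thm:bfn}).
\item
Section~\ref{sec:growth} proves Theorem~\ref{thm:growth} and applies it to toroidal algebras.
\item
Section~\ref{sec:duality} proves Theorem~\ref{thm:duality}. We construct $\sS,\sT$ over $\BC(v)$, compute the images
of the Wilson operators, and then pass to the integral form.
\item
Appendix~\ref{sec:app} computes the Gelfand--Kirillov dimension of the GKLO quotients.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Shifted quantum loop algebras and shuffle algebras.}

Let $\BK$ be a field of characteristic $0$, and let $v\in\BK^\times$ not be a root of unity. Choose positive
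integers $d_i$ such that $b_{ij}=d_ia_{ij}$ is symmetric, and set
\[
  v_i=v^{d_i},\qquad g_{ij}(z,y)=\frac{v^{b_{ij}}z-y}{z-v^{b_{ij}}y},\qquad \zeta_{ij}(z)=\frac{z-v^{-b_{ij}}}{z-1}.
\]
For $\mu\in\BZ^I$, the \textbf{shifted quantum loop algebra} $U_\mu$ is generated over $\BK$ by $e_{i,n},f_{i,n}$
$(n\in\BZ)$ and by the commutative algebra $U^0$ with generators $h_{i,r}$ $(r\neq0)$ and invertible $K_i^+,K_i^-$.
In terms of the series $e_i(z)=\sum_n e_{i,n}z^{-n}$, $f_i(z)=\sum_n f_{i,n}z^{-n}$,
$\boldsymbol\delta(z)=\sum_n z^n$ and
\[
  \varphi_i^+(z)=K_i^+\exp\Big(\sum_{r>0}h_{i,r}z^{-r}\Big),\qquad
  \varphi_i^-(z)=K_i^-z^{\mu_i}\exp\Big(\sum_{r>0}h_{i,-r}z^{r}\Big),
\]
its relations are the Drinfeld--Serre relations and
\begin{gather}
  \varphi^\pm_i(z)e_j(y)=g_{ij}(z,y)e_j(y)\varphi^\pm_i(z),\qquad
  \varphi^\pm_i(z)f_j(y)=g_{ij}(z,y)^{-1}f_j(y)\varphi^\pm_i(z),\label{eq:R1}\\
  e_i(z)e_j(y)=g_{ij}(z,y)e_j(y)e_i(z),\qquad f_i(z)f_j(y)=g_{ij}(z,y)^{-1}f_j(y)f_i(z),\label{eq:R2}\\
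  (v_i-v_i^{-1})[e_i(z),f_j(y)]=\delta_{ij}\,\boldsymbol\delta(z/y)\big(\varphi_i^+(z)-\varphi_i^-(z)\big).\label{eq:R3}
\end{gather}
Here \eqref{eq:R1} is expanded in $z^{\mp1}$, and the denominators in \eqref{eq:R2} are cleared. By~\eqref{eq:R1},
\begin{equation}\label{eq:he}
  [h_{i,r},e_{j,n}]=\tfrac{1}{|r|}(v^{rb_{ij}}-v^{-rb_{ij}})\,e_{j,n+r}.
\end{equation}

Let $U^>$ be the algebra generated by the $e_{i,n}$, subject to~\eqref{eq:R2} and the Serre relations. It maps to
the Feigin--Odesskii shuffle algebra by
\[
  \Psi(e_{i_1,n_1}\cdots e_{i_s,n_s})=
  \operatorname{Sym}\Big(\prod_p x_p^{n_p}\prod_{p<p'}\zeta_{i_pi_{p'}}(x_p/x_{p'})\Big),
\]
where $x_p$ has color $i_p$ and $\operatorname{Sym}$ is the sum over color-preserving permutations.

\begin{Thm}[Negu\c{t}, \cite{Neg22}]\label{thm:shuffle}
Assume $a_{ij}\in\{0,-1\}$ for $i\neq j$, and $d_i=1$. The image of $\Psi$ consists of the fractions
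$f/\prod(x_{i,r}-x_{j,s})$, with the product over unordered pairs of variables of adjacent colors, such that $f$ is
a color-symmetric Laurent polynomial that vanishes at $x_{i,1}=v^2x_{i,2}=vx_{j,1}$ for all adjacent $i,j$.
\end{Thm}

\subsection{GKLO homomorphisms.}\label{ssec:gklo}

Fix an orientation of the Dynkin graph, a field $\BF\supset\BK$, and $\uk\in\BN^I$. Let $\CI$ be a set with $k_i$
elements of each color $i$, permuted by the group $\fS_{\uk}=\prod_i\fS_{k_i}$. We write $|\uk|=\sum_ik_i$ and
$v_a=v_{i(a)}$. Consider the domain
\[
  \CR=\BF[w_a^{\pm1},t_i]_{a\in\CI}^{i\in I},\qquad t_i=\prod_{i(a)=i}w_a^{1/2}.
\]
Let $\sigma_a$ be its automorphism that multiplies $w_a$ by $v_a^2$ and $t_{i(a)}$ by $v_a$. Define
$\CD=\Frac(\CR)[D_a^{\pm1}]_{a\in\CI}$, where the $D_a$ commute and $D_af=\sigma_a(f)D_a$. Set
\[
  W_i(z)=\prod_{i(a)=i}\Big(1-\frac{w_a}{z}\Big),\qquad
  Z_{ji}(z)=t_j^{a_{ji}}\prod_{p=1}^{-a_{ji}}W_j\big(v_j^{1-a_{ji}-2p}z\big).
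\]
Let $P=(P_i)_{i\in I}$ be polynomials in $z^{-1}$ over $\BF$, with nonzero constant terms, such that
\begin{equation}\label{eq:degP}
  \deg P_i=\sum_j k_ja_{ji}-\mu_i.
\end{equation}
For $a\in\CI$ of color $i$, define
\begin{gather}
  \phi_i(z)=\frac{P_i(z)\,t_i^2\prod_{j\neq i}Z_{ji}(z)}{W_i(v_iz)W_i(v_i^{-1}z)},\label{eq:phi}\\
  y_a^+=\frac{P_i(v_i^{-1}w_a)\,t_i^2\prod_{i\to j}Z_{ji}(v_i^{-1}w_a)}
             {(1-v_i^2)\prod_{b\sim a}^{b\neq a}(1-w_b/w_a)}D_a^{-1},\qquad
  y_a^-=\frac{\prod_{j\to i}Z_{ji}(v_iw_a)}{(v_i-v_i^{-1})\prod_{b\sim a}^{b\neq a}(1-w_b/w_a)}D_a.\label{eq:y}
\end{gather}
In finite type, the next result is due to~\cite{GKLO05,FT19a}, with~\eqref{eq:spec} due to~\cite{FT19b,Tsy23}.
We recall the argument, which works for any Cartan matrix.

\begin{Prop}\label{prop:gklo}
There is a homomorphism $\pi_{\uk,P}\colon U_\mu\to\CD$ which sends $\varphi_i^\pm(z)$ to the expansion of
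$\phi_i(z)$ in $z^{\mp1}$, and
\[
  e_{i,n}\mapsto\sum_{i(a)=i}(v_i^{-1}w_a)^ny_a^+,\qquad f_{i,n}\mapsto\sum_{i(a)=i}(v_iw_a)^ny_a^-.
\]
Moreover, there are nonzero $\gamma_\eta\in\Frac(\CR)$ such that for all $x\in U^>$
\begin{equation}\label{eq:spec}
  \pi_{\uk,P}(x)=\sum_{\eta\in\BN^{\CI}}\gamma_\eta\cdot
  \Psi(x)\big(\{v_a^{1-2r}w_a\}_{a\in\CI}^{1\leq r\leq\eta_a}\big)\,D^{-\eta}.
\end{equation}
\end{Prop}

\begin{proof}
For $a\neq b$ of colors $i,j$, and any $l\in I$, inspection of~\eqref{eq:phi} and~\eqref{eq:y} gives
\begin{gather*}
  \phi_l(z)\,y_a^\pm=g_{li}(z,v_i^{\mp1}w_a)^{\pm1}y_a^\pm\phi_l(z),\qquad
  y_a^\pm y_b^\pm=g_{ij}(v_i^{\mp1}w_a,v_j^{\mp1}w_b)^{\pm1}y_b^\pm y_a^\pm,\\
  y_a^+y_b^-=y_b^-y_a^+,\qquad
  \pm(v_i-v_i^{-1})\,y_a^\pm y_a^\mp=\Res_{z=v_i^{\mp1}w_a}\phi_i(z)\frac{dz}{z}.
\end{gather*}
These imply \eqref{eq:R1}--\eqref{eq:R3}. Now expand the image of a monomial in the $e_{i,n}$. The $r$-th factor
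$y_a^+$ from the left carries the spectral value $v_a^{1-2r}w_a$. Since
$\zeta_{ij}(z/y)/\zeta_{ji}(y/z)=g_{ij}(z,y)$, the product of the $y_a^+$ divided by the corresponding product of
$\zeta$-factors depends only on the multiplicities $\eta_a$. The remaining terms of the symmetrization vanish,
because $\zeta_{ii}(v_i^{-2})=0$. This proves~\eqref{eq:spec} for all noncommutative polynomials in the $e_{i,n}$.
As $\Psi$ respects the Serre relations, so does $\pi_{\uk,P}$. The $f_{i,n}$ are treated in the same way.
\end{proof}

A point $w$ of $\operatorname{Spec}\CR$ with values in $\BF$ is \textbf{generic} if the cosets $w_av^{\BZ}$ are
pairwise distinct and contain no zero of any $P_i$. For such $w$ and $n\in\BZ^{\CI}$, let $w(n)$ be the point defined
by $f(w(n))=(\sigma^nf)(w)$. Then $U_\mu$ acts through $\pi_{\uk,P}$ on $M(w)=\bigoplus_n\BF|n\rangle$: functions act
on $|n\rangle$ by their values at $w(n)$, and $D_a$ lowers $n_a$ by $1$. The points $w(n)$ are Zariski dense, so that
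\begin{equation}\label{eq:ann}
  \operatorname{Ann}M(w)=\Ker\pi_{\uk,P}.
\end{equation}

\subsection{Quantum toroidal algebras.}\label{ssec:tor}

Let $(a_{ij})$ be affine and different from $A_1^{(1)}$. Let $\delta,\delta^\vee\in\BN^I$ be the primitive vectors
with $\sum_j a_{ij}\delta_j=0=\sum_j\delta_j^\vee a_{ji}$. The \textbf{quantum toroidal algebra} $\ddot U$ (with
trivial central charges) is the quotient of $U_{\mu=0}$ by $K_i^+K_i^-=1$ and $\prod_iK_i^{\delta_i}=1$, where
$K_i=K_i^+$. It is graded by $\deg e_{i,n}=\alpha_i+n\delta'$ and $\deg f_{i,n}=-\alpha_i+n\delta'$. Taking
$\BF=\BK$, $\uk=N\delta^\vee$ and $P_i=1$, we get a homomorphism
\[
  \pi_N\colon\ddot U\to\CD,\qquad\text{with image denoted by } A_N.
\]

The following maps fix all currents that are not displayed. The first two are automorphisms of $\ddot U$, and the
third is an anti-involution:
\begin{align*}
  s_\epsilon&\colon\ e_i(z)\mapsto\epsilon_ie_i(z),\quad\varphi^\pm_i(z)\mapsto\epsilon_i\varphi^\pm_i(z)
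  \qquad\big(\epsilon_i=\pm1,\ \textstyle\prod_i\epsilon_i^{\delta_i}=1\big),\\
  \tau&\colon\ e_0(z)\mapsto o\,z\,e_0(z),\quad f_0(z)\mapsto o\,z^{-1}f_0(z)\qquad(o=\pm1\text{ a fixed sign}),\\
  \iota&\colon\ e_i(z)\mapsto e_i(z^{-1}),\quad f_i(z)\mapsto f_i(z^{-1}),\quad
  \varphi^\pm_i(z)\mapsto\varphi_i^\mp(z^{-1}).
\end{align*}
The map $\tau$ commutes with $s_\epsilon$. It preserves $\Ker\pi_N$, being induced by the automorphism
$D_a\mapsto o\,(v_aw_a)^{-1}D_a$ $(i(a)=0)$ of $\CD$.

Now let the type be $D$ or $E$, with $d_i=1$ and $\BK=\BC(v)$. Let $\dot U$ be the Drinfeld--Jimbo algebra with
generators $E_i,F_i,K_i^{\pm1}$ $(i\in I)$, modulo $\prod_iK_i^{\delta_i}=1$. It maps to $\ddot U$ in two ways. The
\emph{horizontal} homomorphism $\hor$ sends these generators to $e_{i,0},f_{i,0},K_i^{\pm1}$. The \emph{vertical}
homomorphism $\ver$ is the new Drinfeld realization, and its image is generated by the currents with $i\neq0$.
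Set $\theta=\delta-\alpha_0$ and $K_\theta=K_0^{-1}$. We use the following facts from~\cite{Bec94,Jin98}, in which
$i\neq0$.

\begin{itemize}
\item[(V1)]
The maps $\ver$ and $\hor$ agree on $E_i,F_i,K_i$. Up to $\pm v^{\BZ}$, the element $K_\theta\ver(E_0)$ is an
iterated $v^{\BZ}$-commutator of the $f_{j,n}$ of degree $\delta'-\theta$, and $K_\theta^{-1}\ver(F_0)$ is one of the
$e_{j,n}$ of the opposite degree.
\item[(V2)]
Up to sign, $e_{i,n}$ and $f_{i,n}$ are the $\ver$-images of translates of $E_i$ and $F_i$ under Lusztig's action
of the extended affine braid group.
\item[(V3)]
The coefficients of $K_i^{-1}\varphi_i^+(z)$ are polynomials in $\{\ver(E_j)\}_{j\in I}$, and those of
$K_i\varphi_i^-(z)$ are polynomials in $\{\ver(F_j)\}_{j\in I}$.
\end{itemize}

Let $*$ be the anti-involution of $\dot U$ that fixes all $E_j,F_j$ and inverts all $K_j$.

\begin{Thm}[Laurie, \cite{Lau24}]\label{thm:laurie}
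There is an anti-involution $\psi$ of $\ddot U$ such that $\psi\circ\hor=\ver\circ*$ and $\psi\circ\ver=\hor\circ*$.
\end{Thm}

(In~\cite{Lau24} the two central elements are retained, and $\psi$ exchanges them.) We set $\Theta=\psi\iota$. This
automorphism satisfies $\Theta\hor=\ver$ and maps $\ver(\dot U)$ onto $\hor(\dot U)$. These two subalgebras generate
$\ddot U$ by~\eqref{eq:he}. Hence $\Theta$ acts on degrees by $(\delta,\delta')\mapsto(\delta',-\delta)$, fixing
$\alpha_i$ for $i\neq0$.

\subsection{Coulomb branches.}

We keep the type $D$ or $E$, take $\uk=N\delta$, and make every vertex a source or a sink. The quantized
$K$-theoretic Coulomb branch is the equivariant $K$-theory of the variety of triples of~\cite{BFN18}, for the group
$\prod_iGL(k_i)$ acting on the space of representations of the quiver. Here $v^2$ is the parameter of loop rotation,
see~\cite[\S8]{FT19a}. We only need the following description of it.

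Let $0\leq\beta\leq N\delta$, and let $g$ be a Laurent polynomial that is color-symmetric in two groups of variables,
of sizes $\beta$ and $N\delta-\beta$. The \emph{dressed minuscule monopole operators} are
\[
  M_\beta^+(g)=\sum_{|J|=\beta}g(w_J;w_{\CI\setminus J})\,c_J\,D_J,\qquad
  M_\beta^-(g)=\sum_{|J|=\beta}g(w_J;w_{\CI\setminus J})\,c_{\CI\setminus J}\,D_J^{-1}.
\]

\begin{Thm}[\cite{BFN18,FT19a,FT19b,Wee19}, cf.~\cite{JN26}]\label{thm:bfn}
The algebra $\CA_N$ is a free $R$-module. Equivariant localization identifies it with the $R$-subalgebra of $\CD$
generated by all $M^\pm_\beta(g)$. The localization map remains injective when $v$ is specialized to a complex number.
\end{Thm}

\section{Quotients of finite growth}\label{sec:growth}

Here we prove Theorem~\ref{thm:growth}. The implication (a)$\Rightarrow$(b) is clear, and (c)$\Rightarrow$(a) is
Proposition~\ref{prop:gk}. So we assume~(b), construct a module with annihilator $\fp$, and identify it with some
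$M(w)$.

\subsection{The generic module.}

Let $B=U_\mu/\fp$, let $\Lambda\subset B$ be the image of $U^0$, and let $\BF$ be an algebraic closure of
$\Frac(\Lambda)$. Set
\[
  M=B\otimes_\Lambda\BF.
\]
Since $B$ is a domain, it embeds in $M$, so that $\operatorname{Ann}M=\fp$. For the same reason, and since $\BF$ is
flat over $\Lambda$, every nonzero element of $\Lambda$ acts injectively on $M$.

A \emph{weight} is a character $\chi\colon U^0\to\BF$ that has an eigenvector in $M$. For instance, the generator
$1\otimes1$ has the tautological weight $\chi^\circ$. By the injectivity just noted, every weight has kernel
$\fp^0=\fp\cap U^0$. Consequently:
\begin{equation}\label{eq:galois}
  \text{every weight equals }\gamma\circ\chi^\circ\text{ for some $\BK$-embedding }\gamma\colon\BF\to\BF.
\end{equation}
For a character $\chi$ and $y\in\BF^\times$, let $\chi\mathsf{A}_{i,y}^{\pm1}$ be the character obtained by
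multiplying both series $\chi(\varphi_j^+(z))$, $\chi(\varphi_j^-(z))$ by $g_{ji}(z,y)^{\pm1}$, for all $j$.

\begin{Lem}\label{lem:finite}
(a) $M$ is the direct sum of its generalized weight spaces $M_\chi$. For $x\in M_\chi$, the series $e_i(z)x$ has
components only in finitely many $M_{\chi\mathsf{A}_{i,y}}$, each killed by a power of $z-y$. The same holds for
$f_i(z)x$ and $M_{\chi\mathsf{A}_{i,y}^{-1}}$.

\smallskip\noindent
(b) For a weight $\chi$, the two series $\chi(\varphi_i^\pm(z))$ are expansions of one rational function $\chi_i(z)$.
If $y\in\BF^\times$ is a pole of $\chi_i$, then $\chi\mathsf{A}_{i,y}$ or $\chi\mathsf{A}_{i,y}^{-1}$ is a weight.
\end{Lem}

\begin{proof}
(a) Let $Y\subset M_\chi$ be finite-dimensional and $U^0$-stable. By~\eqref{eq:R1}, the $U^0$-module
$\sum_ne_{i,n}Y$ is a quotient of $\BF[z^{\pm1}]\otimes Y$. The latter is filtered by copies of $\BF[z^{\pm1}]$ on
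which $U^0$ acts by $\chi\mathsf{A}_{i,z}$. By~\eqref{eq:he}, the $U^0$-submodules of each copy are ideals.

Suppose that $\sum_ne_{i,n}Y$ is infinite-dimensional. Then one of these copies is a subquotient of $M$, so that
$\chi\mathsf{A}_{i,y}$ kills $\fp^0$ for every $y\in\BK^\times$. As $\fp^0=\Ker\chi$, this says that the
automorphism of $U^0$ defined by $\mathsf{A}_{i,y}$ maps $\fp^0$ into itself. Hence
$\chi\mathsf{A}_{i,y_1}\cdots\mathsf{A}_{i,y_s}$ kills $\fp^0$ for all $y_1,\ldots,y_s\in\BK^\times$. The value of
this character on $h_{i,r}$ is $\chi(h_{i,r})$ plus a nonzero multiple of $y_1^r+\dots+y_s^r$. Thus
$h_{i,1},\ldots,h_{i,s}$ are algebraically independent in $\Lambda$ for every $s$, contrary to our assumption.

So $\sum_ne_{i,n}Y$ is finite-dimensional, with weights of the form $\chi\mathsf{A}_{i,y}$. On
$\BF[z^{\pm1}]\otimes Y$, the operator $h_{i,1}-(\chi\mathsf{A}_{i,y})(h_{i,1})$ is a nonzero multiple of $z-y$ plus
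a commuting nilpotent operator. This gives the claim on the components. The same reasoning applies to $f_i$.
Therefore $\bigoplus_\chi M_\chi$ is a submodule, and it contains the generator.

(b) Apply $\varphi_i^+(z)-\varphi_i^-(z)\doteq[e_i(z),f_{i,0}]$ to an eigenvector of weight $\chi$, and project to
$M_\chi$. By~(a), the series $\chi(\varphi_i^+(z))-\chi(\varphi_i^-(z))$ is killed by a polynomial $T(z)$, for each of
whose roots $y$ one of $\chi\mathsf{A}_{i,y}^{\pm1}$ is a weight. Then
$T(z)\chi(\varphi_i^+(z))=T(z)\chi(\varphi_i^-(z))$ is a Laurent polynomial, and the claim follows.
\end{proof}

\subsection{Zeros and poles of weights.}

Let $\chi$ be a weight and $y\in\BF^\times$. We record the divisor of $\chi$ on the coset $yv^{\BZ}$ by the vector
$s=(s_j)_{j\in I}$ of Laurent polynomials
\[
  s_j(u)=\sum_{n\in\BZ}\operatorname{ord}_{z=v^ny}(\chi_j)\,u^n.
\]
Its class modulo multiplication by $u^{\BZ}$ depends only on the coset. We call it the \emph{shape} of $\chi$ on that
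coset. By~\eqref{eq:galois}, the finite multiset of nonzero shapes is the same for all weights.

Suppose that $\chi$ and $\chi\mathsf{A}_{i,y}^{\pm1}$ are both weights. Their divisors differ only on $yv^{\BZ}$, so
their shapes on this coset coincide. With $y$ as the base point, this means that
\begin{equation}\label{eq:shape}
  (u^m-1)\,s_j(u)=\pm(u^{-b_{ij}}-u^{b_{ij}})\qquad\forall\ j\in I,
\end{equation}
for some integer $m\neq0$.

\begin{Lem}\label{lem:shape}
(a) For every weight $\chi$, there are $\uk$, $P$ and a generic point $w$ such that each $\chi_i(z)$ is the value of
\eqref{eq:phi} at $w$.

\smallskip\noindent
(b) If $\chi\mathsf{A}_{i,y}^{\pm1}$ is also a weight, then $y=v_i^{\pm1}w_a$ for some $a$ of color $i$.
\end{Lem}

\begin{proof}
(a) Consider a coset that contains a pole of some $\chi_i$, and write $d=d_i$. By Lemma~\ref{lem:finite}(b), an
equation~\eqref{eq:shape} holds with any such pole as the base point. Its case $j=i$ shows that $m$ divides $4d$ and
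that all nonzero coefficients of $s_i$ are equal, hence equal to $-1$.

Now take for $y$ the pole with the smallest exponent, so that $s_i=-1+(\text{positive powers of }u)$. The lowest term
of $(u^m-1)s_i$ is $1$ if $m>0$, and is $-u^m$ if $m<0$. Thus $m=-2d$, and the sign in~\eqref{eq:shape} is negative.
Moving the base point to $v_iy$, we find
\begin{equation}\label{eq:rootshape}
  s_j(u)=\frac{u^{-b_{ij}}-u^{b_{ij}}}{u^{d}-u^{-d}}\qquad\forall\ j\in I.
\end{equation}
This is exactly the contribution to~\eqref{eq:phi} of one variable $w_a=v_iy$ of color $i$.

So we introduce one variable for each coset that contains a pole, and choose square roots $t_i$. After dividing
$\chi_i$ by the contributions of these variables, we are left with a function that has no poles in $\BF^\times$ and
is regular and nonzero at $\infty$. This is $P_i$. Its zeros lie in the other cosets, and~\eqref{eq:degP} follows by
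comparing orders at $z=0$.

(b) Divide~\eqref{eq:shape} by $u-1$ and set $u=1$. As $i$ has a neighbor, the numbers $s_j(1)$ take both signs. Hence
$yv^{\BZ}$ contains a pole, and therefore it contains some $w_a$. Let $l$ be the color of $a$. By~\eqref{eq:shape}
and~\eqref{eq:rootshape}, the vectors $(u^{b_{ij}}-u^{-b_{ij}})_j$ and $(u^{b_{lj}}-u^{-b_{lj}})_j$ are proportional.
If $l\neq i$, this gives
\[
  (u^{2d_i}-u^{-2d_i})(u^{2d_l}-u^{-2d_l})=(u^{b_{il}}-u^{-b_{il}})^2.
\]
Then $d_i=d_l$ and $a_{il}=a_{li}=-2$, which is excluded. So $l=i$. Writing $y=v^cw_a$, we can now
reduce~\eqref{eq:shape} to $u^m-1=\pm u^c(u^{d_i}-u^{-d_i})$. This forces $c=\pm d_i$.
\end{proof}

Let $\uk,P,w$ be attached to $\chi^\circ$, and let $\chi^{(n)}$ be the character given by~\eqref{eq:phi} at $w(n)$.
These characters are pairwise distinct, and the passage to $\chi\mathsf{A}_{i,y}^{\pm1}$ in
Lemma~\ref{lem:shape}(b) changes $n_a$ by $\pm1$. As $M$ is generated in weight $\chi^\circ$, we get
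$M=\bigoplus_{n\in\BZ^{\CI}}M_{\chi^{(n)}}$.

\begin{Lem}\label{lem:simple}
If $x\in M_\chi$ is an eigenvector, then the components of $e_i(z)x$ and $f_i(z)x$ in Lemma~\ref{lem:finite}(a) are
killed by $z-y$ itself. In particular, their coefficients are eigenvectors.
\end{Lem}

\begin{proof}
We treat $e_i$, the case of $f_i$ being symmetric. Let $y=v_iw_a$, with $w_a$ attached to $\chi$, and put
$\chi'=\chi\mathsf{A}_{i,y}$. The span of the $e_{i,n}x$ is $\BF[z^{\pm1}]/(Q)$ for some polynomial $Q$. Suppose that
$(z-y)^2$ divides $Q$. Then $\chi\mathsf{A}_{i,y+\varepsilon}$ defines a homomorphism
$\Lambda\to\BF[\varepsilon]/(\varepsilon^2)$ lifting $\chi'$.

Write the image of $\varphi_i^+(z)$ in $\Lambda[[z^{-1}]]$ as a ratio of two polynomials over $\Lambda$ that are
coprime over $\Frac(\Lambda)$. They stay coprime under the injective map $\chi'$. Applying our homomorphism to this
ratio, we see that the coefficient of $\varepsilon$ has poles only at the poles of $\chi'_i$.

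This coefficient is $\chi_i(z)\,\partial_yg_{ii}(z,y)$. It has a pole at $z=v_i^{-1}w_a$, where $\chi_i$ has a pole
and $\partial_yg_{ii}$ does not vanish. But the poles of $\chi_i'$ on this coset are $v_iw_a$ and $v_i^3w_a$, a
contradiction.
\end{proof}

\begin{Prop}\label{prop:M}
$M\simeq M(w)$.
\end{Prop}

\begin{proof}
By Lemma~\ref{lem:simple}, $U^0$ acts on each $M_{\chi^{(n)}}$ by scalars. Moreover, on this space
\[
  e_{i,r}=\sum_{i(a)=i}\big(v_iw_a(n)\big)^rY_a^+,\qquad f_{i,r}=\sum_{i(a)=i}\big(v_i^{-1}w_a(n)\big)^rY_a^-,
\]
where the operator $Y_a^\pm$ changes $n_a$ by $\pm1$. By~\eqref{eq:R3}, the operator
$\pm(v_i-v_i^{-1})Y_a^\pm Y_a^\mp$ acts there as the residue of $\chi^{(n)}_i(z)\,dz/z$ at $v_i^{\mp1}w_a(n)$. This is
nonzero since $w$ is generic. So $Y_a^+$ is invertible and determines $Y_a^-$. For $a\neq b$, relation~\eqref{eq:R2}
shows that $Y_a^+Y_b^+$ and $Y_b^+Y_a^+$ differ by a value of $g_{i(a)i(b)}$, which is finite and nonzero for the
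same reason.

Fix an order on $\CI$. It follows that the vectors $\prod_a(Y_a^+)^{n_a}(1\otimes1)$ are nonzero and span a submodule.
Hence they form a basis of $M$, in which the action is determined by $\uk,P,w$. The same construction applies to
$M(w)$, starting from $|0\rangle$, and gives the same structure constants.
\end{proof}

Proposition~\ref{prop:M} and~\eqref{eq:ann} yield $\fp=\Ker\pi_{\uk,P}$. This finishes the proof of
Theorem~\ref{thm:growth}.

\subsection{The toroidal case.}

\begin{Cor}\label{cor:descent}
Let $(a_{ij})$ be affine and different from $A_1^{(1)}$.

\smallskip\noindent
(a) The ideals $\fp\subset\ddot U$ such that $\ddot U/\fp$ is a domain of finite Gelfand--Kirillov dimension are the
ideals $\Ker(\pi_Ns_\epsilon)$, $N\geq0$. The dimension equals $2N|\delta^\vee|$.

\smallskip\noindent
(b) For every automorphism $\vartheta$ of $\ddot U$ and every $N$, there is $\epsilon$ such that
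$\vartheta s_\epsilon$ descends to an automorphism of $A_N$.
\end{Cor}

\begin{proof}
(a) By Theorem~\ref{thm:growth}, $\fp$ is the kernel of some $\pi_{\uk,P}$. By~\eqref{eq:degP}, we have
$\sum_i\delta_i\deg P_i=0$. Hence all $P_i$ are constants $\epsilon_i$, and $\uk=N\delta^\vee$. Then
$K_i^\pm\mapsto\epsilon_i\prod_jt_j^{\pm a_{ji}}$, so the relations of $\ddot U$ give $\epsilon_i^2=1$ and
$\prod_i\epsilon_i^{\delta_i}=1$. Thus $\pi_{\uk,P}=\pi_Ns_\epsilon$. The dimension is computed in
Proposition~\ref{prop:gk}.

(b) The image of $\pi_N\vartheta$ is $A_N$. By~(a), its kernel is $\Ker(\pi_Ns_\epsilon)$ for some $\epsilon$, with
the same $N$. Hence $\pi_N\vartheta s_\epsilon$ and $\pi_N$ have the same kernel.
\end{proof}

\begin{Rk}
Part~(b) applies to the automorphisms of~\cite{Mik99} in type $A$, and to those of~\cite{Lau25} in non-simply-laced
types. So the algebras $A_N$ over $\BC(v)$ have an $S$-duality in those cases as well.
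\end{Rk}

\section{$S$-duality in types $D$ and $E$}\label{sec:duality}

We now prove Theorem~\ref{thm:duality}. Throughout this section, the type is $D$ or $E$, every vertex is a source or
a sink, $\BK=\BC(v)$, and $\pi=\pi_N$. We write $\CA=\CA_N\otimes_R\BC(v)$, and let $p_{i,r}=\sum_{i(a)=i}w_a^r$.

\subsection{The automorphisms $\sS$ and $\sT$.}

The algebra $\CD$ is graded by $(\BZ/2)^I$, according to the parities of the exponents of the $t_j$. The element
$\pi(K_i)=t_i^2\prod_{a_{ij}=-1}t_j^{-1}$ has parity $\kappa_i=\sum_{a_{ij}=-1}\alpha_j$. The pair
$(\pi(e_{i,n}),\pi(f_{i,n}))$ has parities $(\kappa_i,0)$ if $i$ is a source, and $(0,\kappa_i)$ if $i$ is a sink.
The same rules define a parity grading on $\ddot U$.

\begin{Lem}\label{lem:even}
$\CA$ is the part of $A_N$ of parity zero. The algebra $\Lambda=\pi(U^0)$ is generated by the $\pi(K_i)$ and the
color-symmetric Laurent polynomials in the $w_a$.
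\end{Lem}

\begin{proof}
We have $|r|\,\pi(h_{i,r})=(v^r+v^{-r})p_{i,r}-\sum_{a_{ij}=-1}p_{j,r}$. This linear system is invertible over
$\BC(v)$, which proves the second claim. By~\eqref{eq:y}, each $\pi(e_{i,n})$ and $\pi(f_{i,n})$ has the form
$M^\mp_{\alpha_i}(g)$ or $\pi(K_i)M^\mp_{\alpha_i}(g)$. A monomial in the $\pi(K_i)$ of parity zero is a Laurent
monomial in the $w_a$. Hence the even part of $A_N$ lies in $\CA$.

For the converse we follow~\cite{FT19b}. Let $g$ be a color-symmetric Laurent polynomial in $\beta$ variables. By
Theorem~\ref{thm:shuffle}, there is $x\in U^>$ such that $\Psi(x)$ has numerator
$g\prod_i\prod_{r\neq s}(x_{i,r}-v^2x_{i,s})$. Only the terms with all $\eta_a\leq1$ survive in~\eqref{eq:spec}. In the
term with support $J$, the binomials involving two indices of $J$ cancel between $\gamma_\eta$ and $\Psi(x)$. Thus
$\pi(x)$ is a unit of $\Lambda$ times $M^-_\beta(gg_0)$, for a monomial $g_0$ independent of $g$. Multiplying by
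$\Lambda$ on the left, we obtain all dressings. So $A_N$ contains all $M_\beta^-(g)$, and likewise all
$M_\beta^+(g)$. These generate $\CA$ by Theorem~\ref{thm:bfn}.
\end{proof}

\begin{Lem}\label{lem:parity}
The automorphisms $\Theta$, $\tau$ and $s_\epsilon$ preserve the parity.
\end{Lem}

\begin{proof}
This is clear for $\tau,s_\epsilon,\iota$. For $\psi$, we must check that $\ver(E_0),\ver(F_0)$ have the same
parities as $e_{0,0},f_{0,0}$. Let $\kappa^+$ and $\kappa^-$ be the linear maps that send $\alpha_i$ to the parities
of $e_{i,0}$ and $f_{i,0}$. We have $\kappa^\pm(\delta)=0$, because the neighbors of a vertex $j$ are all sources or
all sinks, and their labels add up to $2\delta_j$. By~(V1), the parity of $\ver(E_0)$ is
$\kappa^-(\theta)+(\kappa^++\kappa^-)(\theta)=\kappa^+(\theta)=\kappa^+(\alpha_0)$. The case of $F_0$ is the same.
\end{proof}

By Corollary~\ref{cor:descent}(b), we can choose $\epsilon$ such that $\Theta s_\epsilon$ descends to $A_N$. We
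\textbf{define} $\sS$ and $\sT$ as the automorphisms of $A_N$ induced by $\Theta s_\epsilon$ and $\tau$. The
homomorphism $\pi$ is graded if we set $\deg w_a=\delta'$ and $\deg D_a=-\alpha_i+\frac12\sum_{j\to i}k_j\delta'$ for
$i=i(a)$. Combining Lemmas~\ref{lem:even} and~\ref{lem:parity}, we get:

\begin{Prop}\label{prop:ST}
$\sS$ and $\sT$ preserve $\CA$, and they act on degrees as in Theorem~\ref{thm:duality}(a).
\end{Prop}

\subsection{Wilson and 't~Hooft operators.}

We shall use the following observation twice.

\begin{Lem}\label{lem:val}
Let $\nu$ be a valuation on $\Lambda$ with $\nu(v)=0$, and fix a sign $\pm$. If $\nu\geq0$ on the coefficients of
$\pi(K_i^{\mp1}\varphi_i^\pm(z))$ for all $i\neq0$, then $\nu(\sW_{j,\pm r})\geq0$ for all $j\in I$ and $r\geq0$.
\end{Lem}

\begin{proof}
Extend $\nu$ to $\Frac(\CR)$. Our series have constant term $1$, so $\nu\geq0$ on the coefficients of their inverses
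too. By partial fractions, the $n$-th coefficient $(n>0)$ of any of these series equals $\sum_xc_xx^{\pm n}$, where
$x$ runs over its poles and $c_x\neq0$. By the Vandermonde determinant, $\nu(c_xx^{\pm n})$ is bounded below for each
$x$, so that $\pm\nu(x)\geq0$. Finally, every $w_a$ is a zero or a pole of some $\phi_i$ with $i\neq0$, up to a power
of $v$.
\end{proof}

\begin{Prop}\label{prop:hooft}
(a) The operator $\sS(\sW_{i,r})$ involves only those $D^\eta$ with $0\leq\eta_a\leq\delta_i$ for all $a$ and
$\sum_a\eta_a\alpha_{i(a)}=r\delta$.

\smallskip\noindent
(b) We have $\sS(\sW_{0,r})\doteq\sH_r\doteq\sS^{-1}(\sW_{0,-r})$ for $1\leq r\leq N$.
\end{Prop}

\begin{proof}
(a) The last condition just says that the degree is $-r\delta$. Let $j\neq0$. By (V3) and Theorem~\ref{thm:laurie},
$\Theta$ takes the coefficients of $K_j^{-1}\varphi_j^+(z)$ to polynomials in the $f_{l,0}$, and those of
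$K_j\varphi_j^-(z)$ to polynomials in the $e_{l,0}$. Under $\pi$, these become polynomials in the $D_a$ and in the
$D_a^{-1}$, respectively. The lowest exponent of $D_a^{\pm1}$ in $\sS(x)$ is a valuation of $x\in\Lambda$. By
Lemma~\ref{lem:val}, $\sS(\sW_{i,r})$ is thus a polynomial in the $D_a$, and $\sS(\sW_{i,-r})$ is a polynomial in the
$D_a^{-1}$.

The element $\sS(\sW_{i,k_i})$ is invertible in $\CD$, so it has a single term $gD^\eta$. It is
$\fS_{\uk}$-invariant of degree $-N\delta_i\delta$, whence $\eta_a=\delta_i$ for all $a$. The upper bound now follows
from $\sW_{i,r}=\sW_{i,k_i}\sW_{i,r-k_i}$.

(b) As $\delta_0=1$, part (a) lets us write $\sS(\sW_{0,r})=\sum_{|J|=r\delta}g_Jc_JD_J$ with rational functions
$g_J$. The operator $\sW_{0,r}$ commutes with $\pi\ver(\dot U)$. Hence its image commutes with all $\pi(f_{i,0})$ and
$\pi(e_{i,0})$. Taking the coefficients of $D_JD_a$ $(a\in J)$ and $D_JD_b^{-1}$ $(b\notin J)$ in these commutators,
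we see that
\begin{equation}\label{eq:comm}
  g_Jc_JD_J\ \text{ commutes with }\ y_a^-\ (a\in J)\ \text{ and with }\ y_b^+\ (b\notin J).
\end{equation}
For $a,b$ of color $i$, formulas~\eqref{eq:y} read
\[
  y_a^-\doteq\Big(\prod_{j\to i}t_j^{-1}\Big)c_{\{a\}}D_a,\qquad
  y_b^+\doteq w_b^{\ell}\Big(\prod_{i\to j}t_j\Big)c_{\CI\setminus\{b\}}D_{\CI\setminus\{b\}}D_{\CI}^{-1}
\]
for some $\ell\in\BZ$. By~\eqref{eq:cJ}, the operators $c_JD_J$ and $c_{J'}D_{J'}$ commute whenever $J\subset J'$.
So \eqref{eq:comm} amounts to
\[
  \sigma_a(g_J)=v^{-r\sum_{j\to i(a)}\delta_j}g_J\quad(a\in J),\qquad
  \sigma_b(g_J)=v^{-r\sum_{i(b)\to j}\delta_j}g_J\quad(b\notin J).
\]
The monomial $m_J^{-r}$ solves these equations, and a rational function fixed by all the shifts is constant. Thus
$g_J=c\,m_J^{-r}$. The constant $c$ is independent of $J$ by symmetry, and it is nonzero since $\sS$ is injective.

The argument for $\sS^{-1}(\sW_{0,-r})$ is the same, as $\Theta^{-1}\ver=\hor$ takes the coefficients of
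$K_j\varphi_j^-(z)$ to polynomials in the $f_{l,0}$, and those of $K_j^{-1}\varphi_j^+(z)$ to polynomials in the
$e_{l,0}$.
\end{proof}

\subsection{The integral form.}

Set $\hbar=v-v^{-1}$ and $\{x,y\}=(xy-yx)/\hbar$. Let $\CB\subset\ddot U$ be the smallest $R$-subalgebra that contains
all $\hbar e_{i,n},\hbar f_{i,n},K_i^{\pm1}$ and is closed under $\{\,,\}$. This is a toroidal analogue of the RTT
integral form of~\cite{FT19b,HT24}. By~\eqref{eq:R3}, it contains the coefficients of all $\varphi_i^\pm(z)$.

\begin{Lem}\label{lem:B}
The automorphisms $\Theta$, $\tau$ and $s_\epsilon$ preserve $\CB$.
\end{Lem}

\begin{proof}
Again only $\psi$ needs an argument. Define $\dot\CB\subset\dot U$ in the same way from
$\hbar E_i,\hbar F_i,K_i^{\pm1}$, and define $\CB'\subset\ddot U$ from $\hor(\dot\CB)\cup\ver(\dot\CB)$. Then $\psi$
preserves $\CB'$, and we claim that $\CB'=\CB$.

All these algebras are closed under $(x,y)\mapsto(xy-v^nyx)/\hbar$. Hence $\CB'\subset\CB$ by~(V1). For the same
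reason, Lusztig's automorphisms preserve $\dot\CB$. So $\hbar e_{i,n},\hbar f_{i,n}\in\CB'$ for $i\neq0$ by~(V2), and
then $h_{i,\pm1}\in\CB'$ by~\eqref{eq:R3}. For $i$ adjacent to $0$, we have
$\{h_{i,\pm1},e_{0,n}\}=\mp e_{0,n\pm1}$ by~\eqref{eq:he}, and similarly for $f_{0,n}$. This gives the remaining
generators of $\CB$.
\end{proof}

The lemma alone does not suffice, since we have no reason to expect $\pi(\CB)$ to contain $\CA_N$. We compare the two
one prime at a time.

Let $\xi\in\BC^\times$ be equal to $1$ or not a root of unity, and let $\CO\subset\BC(v)$ be the local ring of $\xi$.
Let $\CR_\xi$ be the localization of $\CO[w_a^{\pm1},t_i]$ at the prime ideal $(v-\xi)$. Put
$\CD_\xi=\CR_\xi[D_a^{\pm1}]$ and $\Lambda_\xi=\Lambda\cap\CR_\xi$. The ring $\bar\CD=\CD_\xi/(v-\xi)$ is a domain,
commutative if $\xi=1$. In particular, $\pi(\CB)\subset\CD_\xi$. By Theorem~\ref{thm:bfn},
\begin{equation}\label{eq:lattice}
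  \CA_N=\CA\cap\bigcap_\xi\CD_\xi.
\end{equation}

\begin{Lem}\label{lem:gauss}
Let $\vartheta$ be an automorphism of $A_N$ with $\vartheta(\pi(\CB))=\pi(\CB)$. Then
$\vartheta(\Lambda_\xi)\subset\CD_\xi$, and the induced map $\Lambda_\xi/(v-\xi)\to\bar\CD$ is injective.
\end{Lem}

\begin{proof}
The inclusion follows from Lemma~\ref{lem:val}, applied to the order of vanishing of $\vartheta(x)$ at $v=\xi$. Set
$m=|\CI|$. Since $\Lambda_\xi/(v-\xi)$ is a finitely generated domain of dimension $m$, it remains to show that its
image has transcendence degree at least $m$.

\medskip\noindent
\emph{Case $\xi\neq1$.} Reducing $\vartheta\pi$ modulo $v-\xi$, we get a homomorphism from the toroidal algebra with
$\BK=\BC$ and $v=\xi$. Its image is the reduction of $\pi(\CB)$, which is the algebra $A_N$ at $v=\xi$. By
Corollary~\ref{cor:descent}(a), its kernel is that of some $\pi_Ns_\epsilon$. So the image of $U^0$ has transcendence
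degree $m$, by Proposition~\ref{prop:gk}.

\medskip\noindent
\emph{Case $\xi=1$.} The Poisson bracket of $\bar\CD$ extends to an algebraic closure of its fraction field. The
reduction $\bar\CB$ of $\pi(\CB)$ has transcendence degree $2m$. Indeed, the $w_a$ are algebraic over it, being the
poles of the $\phi_i$, and then so are the $\hbar y_a^\pm$.

Let $\bar e_{i,n},\bar f_{i,n},\bar p_{i,r},\bar W_i(z)$ be the reductions of the $\vartheta$-images of
$\hbar\pi(e_{i,n})$, $\hbar\pi(f_{i,n})$, $p_{i,r}$, $W_i(z)$. Let $X_i$ index the distinct zeros $x_c$ of
$\bar W_i$, with multiplicities $\ell_c$, and let $X=\bigsqcup_iX_i$. Thus $|X|\leq m$. Let $L$ be the field generated
by the $x_c$ and the image of $\Lambda_\xi$. It is Poisson commutative, and it is algebraic both over that image and
over $\BC(x_c)_{c\in X}$. We must show that $\trdeg L\geq m$.

In $A_N$ we have $[p_{j,r},\pi(e_{i,n})]=\delta_{ij}(v^r-v^{-r})\pi(e_{i,n+r})$. Hence
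\begin{equation}\label{eq:classical}
  \sum_{c\in X_j}\ell_cx_c^{r-1}\{x_c,\bar e_{i,n}\}=\delta_{ij}\,\bar e_{i,n+r}\qquad(r\neq0).
\end{equation}
Taking $n=0$ and $j=i$, we get $\bar e_{i,r}=\sum_{c\in X_i}x_c^rY_c^+$ for some elements $Y_c^+$ and all $r\neq0$.
This extends to $r=0$, because both sides satisfy the recursion coming from $W_i(vz)\pi(e_i(z))=0$. In the same way,
$\bar f_{i,r}=\sum_{c\in X_i}x_c^rY_c^-$. Substituting into~\eqref{eq:classical} and its analogue for $f$ gives
\begin{equation}\label{eq:xY}
  \ell_c\{x_c,Y_{c'}^\pm\}=\pm\delta_{cc'}\,x_cY_c^\pm\qquad(c,c'\in X).
\end{equation}
In particular, if $Y_c^+$ or $Y_c^-$ is nonzero, then $x_{c'}\neq x_c$ for every $c'\neq c$, whatever its color.

Now compare coefficients of the functions $(r,s)\mapsto x_c^rx_{c'}^s$ and $(r,s)\mapsto(r+s)x_c^{r+s}$ in the
classical limits of the defining relations. For distinct $c\in X_i$ and $c'\in X_j$, relation~\eqref{eq:R2} gives
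\[
  (x_c-x_{c'})\{Y_c^\pm,Y_{c'}^\pm\}=\pm\tfrac12a_{ij}(x_c+x_{c'})Y_c^\pm Y_{c'}^\pm.
\]
Relation~\eqref{eq:R3} says that $L$ contains
\[
  \{\bar e_{i,r},\bar f_{j,s}\}=\sum_{c\in X_i,\,c'\in X_j}x_c^rx_{c'}^s\{Y_c^+,Y_{c'}^-\}
  -\delta_{ij}\sum_{c\in X_i}\frac{r+s}{\ell_c}\,x_c^{r+s}\,Y_c^+Y_c^-.
\]
So $\{Y_c^+,Y_{c'}^-\}\in L$ and $Y_c^+Y_c^-\in L$ for all $c,c'$.

Therefore the field $L'=L(Y_c^\pm)_{c\in X}$ is closed under the bracket, and $\trdeg L'\leq\trdeg L+|X|$. It
contains the reduction of $\vartheta(\pi(\CB))$, which is $\bar\CB$. Thus $2m\leq\trdeg L+m$, as required.
\end{proof}

\begin{Prop}\label{prop:integral}
For $\vartheta$ as in Lemma~\ref{lem:gauss}, we have $\vartheta(A_N\cap\CD_\xi)=A_N\cap\CD_\xi$.
\end{Prop}

\begin{proof}
The coefficients of the $\hbar y_a^\pm$ and the Vandermonde determinants in the $w_a$ are units of $\CR_\xi$. Hence
the left $\CR_\xi$-span of $\{\hbar\pi(e_{i,n})\}_{n\in\BZ}$ is the bimodule $\bigoplus_{i(a)=i}\CR_\xi D_a^{-1}$,
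and similarly for $f_{i,n}$. It follows that $\CD_\xi=\CR_\xi\,\pi(\CB)$.

Let $G$ be the finite group generated by $\fS_{\uk}$ and by those sign changes of the $t_j$ that fix all $\pi(K_i)$.
It acts on $\CD$ and fixes $A_N$ pointwise. By Lemma~\ref{lem:even}, $\CO[w_a^{\pm1},t_i]^G=\Lambda_\xi$.

Take $x\in A_N\cap\CD_\xi$ and write it as an element of $\CR_\xi\,\pi(\CB)$. Average over $G$, and clear
denominators by a $G$-invariant element. We obtain $fx\in\Lambda_\xi\,\pi(\CB)$ for some $f\in\Lambda_\xi$ that is
not divisible by $v-\xi$. By Lemma~\ref{lem:gauss}, $\vartheta(f)\vartheta(x)\in\CD_\xi$, and $\vartheta(f)$ has
nonzero reduction. As $\bar\CD$ is a domain, we conclude that $\vartheta(x)\in\CD_\xi$. The same applies to
$\vartheta^{-1}$.
\end{proof}

By Lemma~\ref{lem:B}, Proposition~\ref{prop:integral} and~\eqref{eq:lattice}, the automorphisms $\sS$ and $\sT$
preserve $\CA_N$. Combining this with Propositions~\ref{prop:ST} and~\ref{prop:hooft}(b), we obtain
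Theorem~\ref{thm:duality}.

\begin{Cor}\label{cor:integrable}
The operators $\sH_1,\ldots,\sH_N$ of~\eqref{eq:H} commute. Up to scalars, they belong to the family
$\{\sS(\sW_{i,r})\}_{i\in I}^{1\leq r\leq N\delta_i}$ of $|\CI|$ commuting difference operators in $|\CI|$ variables.
This family is algebraically independent, and it remains so at $v=1$.
\end{Cor}

\begin{proof}
The Wilson operators have these properties, and $\sS$ is an automorphism of $\CA_N$.
\end{proof}

\begin{Rk}
The automorphism $\tau$ preserves every ideal $\Ker(\pi_Ns_\epsilon)$, and $\Theta$ permutes these ideals by
Corollary~\ref{cor:descent}(a). Hence $\tau'=\Theta\tau\Theta^{-1}=\psi\tau^{-1}\psi$ descends to $A_N$ with no
correction by signs. By Lemmas~\ref{lem:parity},~\ref{lem:B} and Proposition~\ref{prop:integral}, the whole subgroup
$\langle\tau,\tau'\rangle\subset\operatorname{Aut}(\ddot U)$ thus acts on every $\CA_N$. Its action on degrees maps it
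onto $SL_2(\BZ)$. According to~\cite{Lau25}, for a suitable sign $o$ this subgroup realizes an action on $\ddot U$ of
the universal cover of $SL_2(\BZ)$.
\end{Rk}

\appendix
\section{The growth of the GKLO quotients}\label{sec:app}

We return to the setting of Subsection~\ref{ssec:gklo}, and write $m=|\uk|$.

\begin{Prop}\label{prop:gk}
The image $A$ of $\pi_{\uk,P}$ is a domain of finite Gelfand--Kirillov dimension over $\BK$. If $\BF=\BK$, then this
dimension is $2m$, and the image of $U^0$ has transcendence degree $m$.
\end{Prop}

\begin{proof}
The algebra $\CD$ is a domain, and so is $A$. Assume first that $\BF=\BK$.

The $w_a$ are algebraic over the image of $U^0$, since $v_aw_a$ is a pole of $\phi_{i(a)}$. This gives the last
claim. Let $V\subset A$ be a finite-dimensional subspace that contains $1$, the images of $e_{i,n},f_{i,n}$ for
$0\leq n<k_i$, and $m$ algebraically independent elements of the image of $U^0$. The left $\Frac(\CR)$-span of $V^n$
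contains all $D^\eta$ with $\sum_a|\eta_a|\leq n$. Hence $\dim V^{2n}\geq\binom{n+m}{m}^2$, and the dimension is at
least $2m$.

For the upper bound, let $x=\sum_\eta x_\eta D^\eta\in A$. The poles of $x_\eta$ lie on divisors
$w_a=v_a^{2s}w_b$ with $a\sim b$. We claim that they are \emph{simple}. The images of the generators preserve
$\CR^{\fS_{\uk}}$ when acting as difference operators, since a symmetric function has no simple poles on diagonals.
So we have an $\CR$-linear map
\[
  \CR\otimes\CR^{\fS_{\uk}}\to\CR,\qquad g\otimes f\mapsto g\sum_\eta x_\eta\,\sigma^\eta(f).
\]
Fix $\eta$ and a component $Z$ of such a divisor. At the generic point of $Z$, the colored multiset
$\{v_c^{2\eta'_c}w_c\}_{c\in\CI}$ agrees with that of $\eta$ for at most one $\eta'\neq\eta$, obtained by exchanging
the entries $a$ and $b$. For this $\eta'$, put $f_{\eta'}=\sum_cw_c$. Then
$\sigma^\eta f_{\eta'}-\sigma^{\eta'}f_{\eta'}$ is a nonzero linear form, so it vanishes on $Z$ to order at most one.
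For every other $\eta'\neq\eta$ that occurs in $x$, choose a symmetric polynomial $f_{\eta'}$ for which this
difference does not vanish on $Z$. Applying our map to $\prod_{\eta'}(1\otimes f_{\eta'}-\sigma^{\eta'}f_{\eta'}\otimes1)$
gives
\[
  x_\eta\prod_{\eta'}\big(\sigma^\eta f_{\eta'}-\sigma^{\eta'}f_{\eta'}\big)\in\CR,
\]
which proves the claim.

Now let $V\subset A$ be any finite-dimensional subspace, and let $x\in V^n$. The exponents $\eta$ that occur, the
integers $s$ of the poles, and the orders of growth of $x_\eta$ as any $w_a$ tends to $0$ or $\infty$ are all $O(n)$.
By the claim, the $x_\eta$ have a common denominator of degree $O(n)$ that depends only on $V$ and $n$. So there are
$O(n^m)$ exponents $\eta$, and each numerator lies in a space of dimension $O(n^m)$. Hence $\dim V^n=O(n^{2m})$.

For general $\BF$, the same count applies, with the finitely many coefficients of the $P_i$ treated as additional
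variables. It gives a polynomial bound.
\end{proof}

\begin{thebibliography}{GKLO05}

\bibitem[AS24]{AS24} D.~Allegretti, P.~Shan, \emph{Skein algebras and quantized Coulomb branches}, arXiv:2401.06737.

\bibitem[Bec94]{Bec94} J.~Beck, \emph{Braid group action and quantum affine algebras},
Comm. Math. Phys. \textbf{165} (1994).

\bibitem[BFN18]{BFN18} A.~Braverman, M.~Finkelberg, H.~Nakajima, \emph{Towards a mathematical definition of Coulomb
branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).

\bibitem[CW23]{CW23} S.~Cautis, H.~Williams, \emph{Canonical bases for Coulomb branches of 4d $\mathcal N=2$ gauge
theories}, arXiv:2306.03023.

\bibitem[Che05]{Che05} I.~Cherednik, \emph{Double affine Hecke algebras}, Cambridge University Press, 2005.

\bibitem[FT19a]{FT19a} M.~Finkelberg, A.~Tsymbaliuk, \emph{Multiplicative slices, relativistic Toda and shifted
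quantum affine algebras}, Progr. Math. \textbf{330} (2019).

\bibitem[FT19b]{FT19b} M.~Finkelberg, A.~Tsymbaliuk, \emph{Shifted quantum affine algebras: integral forms in
type $A$}, Arnold Math. J. \textbf{5} (2019).

\bibitem[FO10]{FO10} V.~Futorny, S.~Ovsienko, \emph{Galois orders in skew monoid rings}, J. Algebra \textbf{324} (2010).

\bibitem[GKLO05]{GKLO05} A.~Gerasimov, S.~Kharchev, D.~Lebedev, S.~Oblezin, \emph{On a class of representations of
quantum groups}, Contemp. Math. \textbf{391} (2005).

\bibitem[HZ24]{HZ24} D.~Hernandez, H.~Zhang, \emph{Shifted Yangians and polynomial $R$-matrices},
Publ. Res. Inst. Math. Sci. \textbf{60} (2024).

\bibitem[HT24]{HT24} Y.~Hu, A.~Tsymbaliuk, \emph{Shuffle algebras and their integral forms: specialization map
approach in types $B_n$ and $G_2$}, Int. Math. Res. Not. (2024).

\bibitem[JN26]{JN26} S.~Jindal, A.~Negu\c{t}, \emph{$K$-theoretic Hall algebras and Coulomb branches}, arXiv:2605.19487.

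\bibitem[Jin98]{Jin98} N.~Jing, \emph{On Drinfeld realization of quantum affine algebras}, in: The Monster and Lie
algebras, de Gruyter, 1998.

\bibitem[Kap06]{Kap06} A.~Kapustin, \emph{Wilson--'t Hooft operators in four-dimensional gauge theories and
$S$-duality}, Phys. Rev. D \textbf{74} (2006).

\bibitem[KMV97]{KMV97} S.~Katz, P.~Mayr, C.~Vafa, \emph{Mirror symmetry and exact solution of 4D $N=2$ gauge
theories, I}, Adv. Theor. Math. Phys. \textbf{1} (1997).

\bibitem[Lau24]{Lau24} D.~Laurie, \emph{Automorphisms of quantum toroidal algebras from an action of the extended
double affine braid group}, Algebr. Represent. Theory \textbf{27} (2024).

\bibitem[Lau25]{Lau25} D.~Laurie, \emph{Tensor products, $q$-characters and $R$-matrices for quantum toroidal
algebras}, arXiv:2503.08839.

\bibitem[Mik99]{Mik99} K.~Miki, \emph{Toroidal braid group action and an automorphism of toroidal algebra
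$U_q(\mathfrak{sl}_{n+1,tor})$ $(n\geq2)$}, Lett. Math. Phys. \textbf{47} (1999).

\bibitem[MY14]{MY14} E.~Mukhin, C.~Young, \emph{Affinization of category $\mathcal O$ for quantum groups},
Trans. Amer. Math. Soc. \textbf{366} (2014).

\bibitem[MW26]{MW26} D.~Muthiah, A.~Weekes, \emph{Coulomb branches, quantized zastavas, Kac polynomials, and shuffle
algebras}, arXiv:2607.24711.

\bibitem[Neg22]{Neg22} A.~Negu\c{t}, \emph{Quantum loop groups for symmetric Cartan matrices}, arXiv:2207.05504.

\bibitem[SV11]{SV11} O.~Schiffmann, E.~Vasserot, \emph{The elliptic Hall algebra, Cherednik Hecke algebras and
Macdonald polynomials}, Compos. Math. \textbf{147} (2011).

\bibitem[Tsy23]{Tsy23} A.~Tsymbaliuk, \emph{Difference operators via GKLO-type homomorphisms: shuffle approach and
application to quantum $Q$-systems}, Lett. Math. Phys. \textbf{113} (2023).

\bibitem[VV96]{VV96} M.~Varagnolo, E.~Vasserot, \emph{Schur duality in the toroidal setting},
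Comm. Math. Phys. \textbf{182} (1996).

\bibitem[Wee19]{Wee19} A.~Weekes, \emph{Generators for Coulomb branches of quiver gauge theories}, arXiv:1903.07734.

\end{thebibliography}

\end{document}
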